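\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\D}{\mathbb D}\newcommand{\Ft}{\mathbb F_2}
\newcommand{\F}{\mathcal F}\newcommand{\K}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cL}{\mathcal L}
\newcommand{\bu}{\mathbf u}
\newcommand{\Diff}{\mathrm{Diff}}\newcommand{\id}{\mathrm{id}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{thmm}{Theorem}\renewcommand{\thethmm}{\Alph{thmm}}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\newtheorem{obs}[teo]{Remark}
\numberwithin{equation}{section}

\title[Topological equivalence is not Borel]{Topological equivalence of germs\\
of holomorphic foliations is not Borel}
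\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the topological classification of germs of singular foliations on
$(\C^2,0)$ and of germs of biholomorphisms of $(\C,0)$ in the presence of small
divisors. For every irrational $\alpha$ that fails the Brjuno condition, we
prove that topological conjugacy of germs with multiplier $e^{2\pi i\alpha}$ is
a complete analytic relation. It is therefore not Borel, although holomorphic
conjugacy is. The same holds for topological equivalence of saddles with a
non-Brjuno index, and of generalized curves with any prescribed reducible
separatrix. Hence the classification known for generic foliations has no
extension to all germs.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Two germs of singular holomorphic foliations on $(\C^2,0)$ are
\emph{topologically equivalent} if a germ of homeomorphism sends the leaves of
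one onto the leaves of the other. For generic \emph{generalized curves}
(foliations whose reduction has no saddle-node \cite{CLS}), Mar\'in, Mattei and
Salem \cite{MMS} have described the equivalence classes. Once the marked
exceptional divisor, the Camacho-Sad indices and the holonomy representations
are fixed, the remaining invariants form an explicit abelian group of finite
dimension. The goal of the theory is a classification of all germs
\cite[Introduction]{Survey}.

Without genericity the question is open even for reduced singularities.
Hyperbolic singularities, nodes, resonant saddles and saddle-nodes have been
treated (see \cite{Survey}), and an irrational saddle whose index satisfies the
Brjuno condition is linearizable \cite{Brjuno}. There remain the
non-linearizable irrational saddles. Their holonomies are the \emph{Cremer
germs}, the non-linearizable germs of $(\C,0)$ with an irrational rotation as
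linear part. Yoccoz \cite{Yoccoz} showed that for each non-Brjuno multiplier
they form a continuum of holomorphic conjugacy classes. Their dynamics,
holomorphic invariants and quasiconformal deformations were studied in
\cite{PM,Biswas1,Biswas2}. No topological classification is known.

We prove that none exists. A classification computes an invariant from the
Taylor coefficients of a germ, and compares two invariants by a criterion such
as equality, holomorphic conjugacy, or congruence modulo a countable subgroup.
Any such procedure makes the set of equivalent pairs a Borel set.

\medskip
\noindent\textbf{MAIN RESULT.} {\it
\begin{enumerate}[(a)]
\item For every irrational non-Brjuno number $\alpha$, the pairs of
topologically conjugate germs of $(\C,0)$ with multiplier $e^{2\pi i\alpha}$
form a complete analytic set. In particular this set is not Borel.
\item For every germ of plane curve with at least two branches, the same holds
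for the pairs of topologically equivalent generalized curves having this curve
as separatrix set, even with suitably fixed Camacho-Sad indices.
\end{enumerate}}
\medskip

Non-Borel conjugacy relations are known for ergodic transformations \cite{FRW},
smooth diffeomorphisms \cite{FG} and minimal Cantor systems \cite{Deka}. Those
constructions use symbolic dynamics or $C^\infty$ surgery, which do not carry
over directly to analytic maps, cf.\ \cite[\S1.1.1]{Questions}. Goncharuk
\cite{Goncharuk} proved that analytic flows on the torus have no complete
numerical invariant. A statement of that weaker kind would not obstruct the
program of \cite{MMS}, whose moduli groups already include quotients of $\C$ by
dense countable subgroups.

\section{Statement of results}

\subsection{Classification problems}
Spaces of germs carry the topology and the Borel structure given by the Taylor
coefficients. A set is \emph{analytic} if it is a Borel image of a Polish space.
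It is \emph{complete analytic} if, moreover, every analytic set is its preimage
under a Borel map. Such a set is not Borel \cite{Kechris}. Topological conjugacy
and topological equivalence are analytic sets of pairs, since they assert the
existence of a homeomorphism satisfying a Borel condition.

An equivalence relation $\sim$ \emph{reduces} to another one $\sim'$ if there is
a Borel map $\Xi$ such that $x\sim y$ if and only if $\Xi(x)\sim'\Xi(y)$. Let
$\mathsf E_1$ be the relation on sequences $(x_i)$ of elements of $\{0,1\}^\N$
defined by ``$x_i=y_i$ for all large $i$''.

\begin{defin}
An equivalence relation is \emph{wild} if it is complete analytic as a set of
pairs, and $\mathsf E_1$ reduces to it.
\end{defin}

By the first property, a wild relation reduces to no Borel equivalence relation.
By the second and a theorem of Kechris and Louveau \cite{KL}, it does not reduce
to the orbit relation of any Borel action of a Polish group. This also excludes
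invariants such as the isomorphism type of a countable group or graph.

\subsection{Cremer germs}
Let $\Diff_\alpha$ be the set of $f\in\Diff(\C,0)$ with $f'(0)=e^{2\pi i\alpha}$.
An irrational number with convergents $p_n/q_n$ is a \emph{Brjuno number} if
$\sum q_n^{-1}\log q_{n+1}<\infty$. In that case every element of $\Diff_\alpha$
is linearizable \cite{Brjuno}, so there is a single conjugacy class.

\begin{thmm}\label{A}
If $\alpha$ is irrational and not a Brjuno number, then topological conjugacy on
$\Diff_\alpha$ is wild.
\end{thmm}

\begin{obs}
Holomorphic conjugacy and quasiconformal conjugacy are $\sigma$-compact sets of
pairs, by normal families, and so they are Borel. The failure of the Borel
property is thus specific to the topological problem.
\end{obs}

\subsection{Foliations with prescribed separatrices}
Let $S$ be a germ of reduced curve in $(\C^2,0)$ with at least two branches.
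Write $S=\{PQ=0\}$ with $Q$ irreducible. Let $\K$ be the compact set of
holomorphic functions $A$ on $\{|x|,|y|<2\}$ with $|A|\le 1/8$. Fix $\lambda>0$.
For $A\in\K$, let $\F_A$ be the foliation defined by
\[
\omega_A=P\,dQ+\lambda Q\,\bigl(1+PQ\,A(P,Q)\bigr)\,dP .
\]
We will see that all the $\F_A$ are non-dicritical generalized curves with
separatrix set $S$, with the same marked exceptional divisor and the same
Camacho-Sad indices. For $(P,Q)=(x,y)$ they represent all the saddles with
eigenvalue ratio $-\lambda$.

\begin{thmm}\label{B}
Let $\lambda>0$ be irrational. If $\lambda$ is a Brjuno number, all the $\F_A$
are topologically equivalent. Otherwise topological equivalence on the family
$(\F_A)_{A\in\K}$ is wild.
\end{thmm}

In the notation of \cite{MMS}, the quotient
$[\mathsf{Fol}(\mathcal E^\diamond)]_{\mathcal C^0}$ therefore has no Borel
description when $\mathcal E^\diamond$ is the marked divisor of these
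foliations. Both theorems hold whether or not the homeomorphisms are required to
preserve orientations. We do not treat irreducible separatrices, and we do not
know whether isomorphism of countable graphs reduces to these relations.

\subsection{Labelled trees}\label{labels}
The vertices of level $n$ of the binary tree are the elements of $\Ft^n$. For
$t=(t_0,t_1,\dots)\in\Ft^\N$ write $t|n=(t_0,\dots,t_{n-1})$, and let $0_n$ be
the zero of $\Ft^n$. Fix a function $k:\N\to\N$ that takes each value infinitely
often, and call $k(n)$ the \emph{weight} of the level $n$. A set of levels is
\emph{thin} if it contains only finitely many levels of each weight. A
\emph{labelling} is a map $u:\bigsqcup_n\Ft^n\to\Ft$.

\begin{defin}
We write $u\approx u'$ if there is $t\in\Ft^\N$ with $t_0=0$ such that
\[
\{n: u(v)\ne u'(v+t|n)\text{ for some }v\in\Ft^n\}
\]
is thin. We write $u\rightsquigarrow u'$ if there is $t\in\Ft^\N$ such that
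$\{n:u(0_n)\neq u'(t|n)\}$ is thin.
\end{defin}

Theorems \ref{A} and \ref{B} follow from the next statement.

\begin{thmm}\label{C}
Let $\alpha$ be irrational and not a Brjuno number, and let $d\ge1$ be an
integer. There is a Borel map that assigns to each sequence
$\bu=(u_i)_{i\in\N}$ of labellings a germ $f_\bu\in\Diff_\alpha$, with the
following properties.
\begin{enumerate}[(a)]
\item If $u_i\approx u'_i$ for all large $i$, then $f_\bu$ and $f_{\bu'}$ are
conjugate by an orientation preserving homeomorphism $h$ such that $h(z)/z$ has a
limit in $\C^*$ at $0$.
\item If $f_\bu^d$ is topologically conjugate to $f_{\bu'}^{d}$ or to
$f_{\bu'}^{-d}$, then $u_i\rightsquigarrow u'_i$ for all large $i$.
\end{enumerate}
\end{thmm}

The germ $f_\bu$ contains, for each $i$, a binary tree of nested periodic discs.
Each disc contains a repelling periodic point and some attracting ones, and the
label decides how far apart they are. A conjugacy must preserve the tree. Being
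uniformly continuous, it can change the labels only on a thin set of levels.

Section \ref{tools} presents two classical tools. Section \ref{base} gives a
version, adapted to our needs, of the construction of small cycles due to Yoccoz
\cite{Yoccoz} and developed by P\'erez-Marco \cite{PM}. The trees of discs are
built in Section \ref{trees}, by successive perturbations in the manner of
Anosov and Katok \cite{AK}. Theorems \ref{C}, \ref{A} and \ref{B} are proved in
Sections \ref{proofC}, \ref{proofA} and \ref{proofB}. The idea of coding
branches of trees by coherent choices of symmetries comes from \cite{FRW}.

\section{Straightening and linking numbers}\label{tools}

We denote by $\D_r$ and $\Delta_r$ the open and closed discs of radius $r$
centred at $0$, and we put $\Delta=\Delta_1$. Distances between maps are uniform
distances. A cycle is \emph{attracting} if the iterates of a neighborhood
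converge uniformly to it, and \emph{repelling} if it is attracting for the
inverse map. In both cases we call it \emph{hyperbolic}.

The first lemma is the argument of Sullivan \cite{Sullivan} and Tukia
\cite{Tukia}.

\begin{lema}\label{straight}
Let $U=\D_r$, and let $F$ be a quasiconformal embedding of a neighborhood of
$\overline U$ in $\C$, fixing $0$. For $z\in U$, let $K(z)$ be the supremum of
the dilatations at $z$ of the iterates $F^j$, $j\in\Z$, for which the orbit
segment between $z$ and $F^j(z)$ lies in $U$. Suppose that $K$ is essentially
bounded. Then there is a quasiconformal homeomorphism $\psi$ of $\C$ fixing $0$
and $1$, conformal outside $\overline U$, with dilatation at most $K(z)$ almost
everywhere in $U$, such that $\psi F\psi^{-1}$ is holomorphic on
$\psi(U\cap F^{-1}U)$.

If $F$ depends continuously on a parameter and the bound on $K$ is uniform, then
$\psi$ is a Borel function of the parameter.
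\end{lema}

\begin{proof}
The conformal structures at $z$ form a hyperbolic plane. The pull-backs of the
standard structure by the iterates under consideration form a bounded subset
$M(z)$ of it. If $z$ and $F(z)$ are in $U$, then $DF$ induces an isometry that
sends $M(F(z))$ onto $M(z)$. So the centre $\mu(z)$ of the smallest ball
containing $M(z)$ defines an invariant structure. Its dilatation is at most
$K(z)$, because balls are convex. Extend $\mu$ by the standard structure and
apply the measurable Riemann mapping theorem.

The structure $\mu(z)$ is a Borel function of $z$ and the parameter together.
Under a uniform bound on the dilatation, $\psi$ depends continuously on
$\mu\in L^1(U)$. This gives the last assertion.
\end{proof}

The second tool is the linking number of two periodic points, as used by
Gambaudo and Ghys \cite{GG}. Here arguments are measured in turns, that is,
modulo $1$. Let $F$ be an orientation preserving embedding of an open disc $D$
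in $\C$. The function $(F(x)-F(y))/(x-y)$ has degree zero when $y$ turns around
$x$. So it has a continuous argument $\theta_F(x,y)$ on the set of pairs of
distinct points of $D$, unique up to an integer constant. For periodic points
$x\neq y$ with orbits in $D$, let $\ell_F(x,y)\in\R/\Z$ be the mean of
$\theta_F$ along the orbit of $(x,y)$.

\begin{lema}\label{link}
\begin{enumerate}[(1)]
\item Suppose that $F$ and $F'$ fix $0$, and that a germ of homeomorphism $h$
conjugates $F^d$ to $F'^{\pm d}$. Then
$d\,\ell_{F'}(h(x),h(y))=\pm d\,\ell_F(x,y)$ for orbits close to $0$.
\item Let $B,B'$ be disjoint closed Jordan discs or points, with orbits in $D$,
each mapped onto itself by $F^N$. Then $\ell_F$ is constant on the pairs of
periodic points in $B\times B'$, and $N\ell_F=0$ there.
\item Let $\phi$ be a conformal embedding of a neighborhood of $\Delta$ such that
the orbit of $\phi(\Delta)$ lies in $D$ and $F^N\phi=\phi g$, where $g$ is a
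homeomorphism of $\Delta$ fixing $0$. Let $R$ be the rotation by $\varrho$ turns
and $z\ne0$ a periodic point of $g$. If $g=R$ on the orbit of $z$ and
$|g-R|<|z|$ on the circle through $z$, then
$N\ell_F(\phi(0),\phi(z))=\varrho$.
\end{enumerate}
\end{lema}

\begin{proof}
(1) On a small disc we have $\theta_{GF}=\theta_G\circ(F\times F)+\theta_F$, up
to an integer constant. Hence $\ell_{F^j}=j\ell_F$ for $j\in\Z$, and an
orientation preserving conjugacy changes $\theta_F$ by a coboundary. Complex
conjugation changes its sign.

(2) The function $x-y$ has a continuous argument $a(x,y)$ on $B\times B'$. The
function
\[
\textstyle\sum_{j<N}\theta_F(F^jx,F^jy)-a(F^Nx,F^Ny)+a(x,y)
\]
is continuous and integer valued, hence equal to a constant $m$. Taking means
gives $\ell_F=m/N$.

(3) The function $(\phi(z)-\phi(0))/z$ has a continuous argument $a$ on
$\Delta$. So
\[
\textstyle\sum_{j<N}\theta_F(F^j\phi(0),F^j\phi(z))-a(g(z))+a(z)
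\]
is a continuous argument of $g(z)/z$ on $\Delta\setminus\{0\}$. On the circle we
have $|g/R-1|<1$. Therefore this argument takes one and the same value,
congruent to $\varrho$, at all points of the circle where $g=R$. Take the mean
along the orbit.
\end{proof}

\section{Small cycles of finite order}\label{base}

From now on $\alpha$ and $d$ are as in Theorem \ref{C}.

\begin{prop}\label{small}
There is $f\in\Diff_\alpha$, holomorphic and injective near $\Delta_2$ and
without hyperbolic cycles in $\Delta_2$, that has a sequence of cycles tending
to $0$ whose first return maps have finite order greater than $d$.
\end{prop}

\begin{proof}
\emph{Step 1: arithmetic.} Fix $M>\max(d,10^4)$. The denominators of the
convergents grow at least geometrically, so $\sum 1/q_n$ and
$\sum q_n^{-1}\log q_n$ converge. Hence $\sum q_n^{-1}\log(q_{n+1}/q_n)$
diverges, even when restricted to the indices with $q_{n+1}\ge Mq_n$. Keep only
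the convergents with these indices and renumber them. Put
\[
\beta_n=q_n^2\Bigl(\frac{p_{n+1}}{q_{n+1}}-\frac{p_n}{q_n}\Bigr).
\]
All the later convergents lie between two consecutive ones. Consequently
\begin{equation}\label{arith}
\frac{q_n}{q_{n+1}}\le|\beta_n|\le\frac1M,\qquad
\sum\frac1{q_n}<\infty,\qquad \sum\frac1{q_n}\log\frac1{|\beta_n|}=\infty .
\end{equation}

\emph{Step 2: one modification.} We fix $n$ and mostly omit it from the notation.
Let $R$ be the rotation by $p/q$ turns, and put $Z=z^{-q}$. Consider
\[
V=\bigl(\tfrac1{10}-2\pi i\beta Z\bigr)\partial_Z=-2\pi i\beta(Z-Z_*)\partial_Z,
\qquad \rho=|Z_*|=\frac1{20\pi|\beta|}>150 .
\]
Multiply $V$ by a fixed smooth function of $|Z|$, with values in $[0,1]$, equal
to $0$ for $|Z|\le3/2$ and to $1$ for $|Z|\geq2$. The result lifts to a smooth
$R$-invariant field $\widetilde V$ on $\Delta$, holomorphic for $|Z|>2$ and
vanishing near $\partial\Delta$. Its $\bar\partial$ derivative, computed in the
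$Z$-plane, is bounded by a universal constant. So its flow up to time $1$ is
$K$-quasiconformal for a universal $K$. Put
\[
G=R\circ\exp(\widetilde V/q),\qquad
\Sigma=\{z:1\le|Z|\le10,\ |\arg z|\le2\pi/q\}.
\]
For $|Z|\le4$ the speed in the $Z$-plane is less than $1/5$. Hence $G$ is
holomorphic for $|Z|>3$. Starting from $|Z|\le3$, the flow up to time $1$ stays
in $|Z|\le4$ and changes $\arg z$ by at most $1/(5q)$. Some power of $R$ brings
$\arg z$ into $[-\pi/q,\pi/q]$. Therefore
\begin{equation}\label{exit0}
\text{if $|Z|\le3$, then one of $z,G(z),\dots,G^{q-1}(z)$ lies in $\Sigma$.}
\end{equation}

Let $Z_0=-3Z_*/\rho=\pm3i$. The set $\{z:|Z-Z_*|\ge\rho+3\}$, which includes
$z=0$, is a disc contained in $\{|Z|\geq 3\}$. It is mapped conformally onto
$\Delta$ by a coordinate $\zeta$ with
\[
\zeta^q=\frac{Z_0-Z_*}{Z-Z_*}.
\]
We choose $\zeta$ so that $\zeta=1$ at a point with $|\arg z|=\pi/(2q)$. In this
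coordinate $G$ is the rotation by $p/q+\beta/q^2=p_{n+1}/q_{n+1}$ turns.

If $\zeta\in\Sigma_{n+1}$, then $|q\log\zeta|\le7|\beta|$ by \eqref{arith}.
Hence $|Z-Z_0|\le8(\rho+3)|\beta|<1$. Since $\Sigma_{n+1}$ is connected and
contains $1$, it follows that
\begin{equation}\label{nest}
\zeta_n^{-1}(\Sigma_{n+1})\subset\Sigma_n .
\end{equation}

\emph{Step 3: iteration.} Put $\phi_0=\id$, $\phi_{n+1}=\phi_n\zeta_n^{-1}$ and
$W_n=\phi_n(\Delta)$. Let $F_0=R_0$. Let $F_{n+1}=\phi_nG_n\phi_n^{-1}$ on $W_n$,
and $F_{n+1}=F_n$ elsewhere. The $F_n$ are $K$-quasiconformal diffeomorphisms of
$\C$. Each $F_n$ is conformally conjugate to $R_n$ near $W_n$, and preserves the
sets $W_m\setminus W_{m+1}$ for $m<n$.

Let $U=\{|z|^{q_0}<1/10\}$. By \eqref{nest} it is disjoint from all the sets
$\phi_m(\Sigma_m)$. Consider an orbit segment of $F_n$ in
$U\cap(W_m\setminus W_{m+1})$. The map is holomorphic along it until it first
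reaches $|Z|\le3$. By \eqref{exit0} at most $q_m$ steps follow, and they
correspond to a flow time at most $1$. So Lemma \ref{straight} applies to $F_n$
with the bound $K$, and gives maps $f_n=\psi_nF_n\psi_n^{-1}$. A cycle in
$U\cap(W_m\setminus W_{m+1})$ never reaches $|Z|\le3$, and $G_m$ acts on $Z$ near
it as a rational rotation. Hence some iterate of $F_n$ is the identity near any
cycle in $U$.

Along a subsequence, $F_n\to F$ and $\psi_n\to\psi$. Then $f_n$ converges to
$f=\psi F\psi^{-1}$, which is holomorphic near $0$. Since
$f_n'(0)=e^{2\pi ip_n/q_n}$, we have $f\in\Diff_\alpha$. A hyperbolic cycle of
$f$ near $0$ would persist for $f_n$, so there is none.

The points of $W_n$ where $Z=Z_*$ form a cycle $c_n$ of period $q_n$. Near it we
have $F=F_{n+1}$. Its return map is conjugate to the rotation by $-\beta_n$
turns, which has finite order at least $M$.

\emph{Step 4: the cycles are small.} We claim that for each $\varepsilon>0$,
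infinitely many $c_n$ lie in $\D_\varepsilon$. Put $\lambda_n=|\phi_n'(0)|$. Then
$\lambda_{n+1}=(\rho_n+3)^{-1/q_n}\lambda_n$, so $\lambda_n\to0$ by
\eqref{arith}.

Suppose that $c_n\not\subset\D_\varepsilon$ for $n\geq n_0$. Choose $r_{n_0}<1$
with $\phi_{n_0}(\Delta_{r_{n_0}})\subset\D_\varepsilon$. If
$\phi_n(\Delta_{r_n})\subset\D_\varepsilon$, then $r_n^{-q_n}>\rho_n$. So
$|Z-Z_*|\ge2r_n^{-q_n}$ implies $|z|\le r_n$. Thus the number
\[
r_{n+1}=r_n\bigl((\rho_n+3)/2\bigr)^{1/q_n}
\]
is less than $1$ and satisfies
$\phi_{n+1}(\Delta_{r_{n+1}})\subset\D_\varepsilon$. Now
$\lambda_{n+1}r_{n+1}=2^{-1/q_n}\lambda_nr_n$. By \eqref{arith} the products
$\lambda_nr_n$ are bounded away from $0$, a contradiction. This proves the
claim, and a dilation of the variable completes the proof.
\end{proof}

From now on $q_i$ denotes a period rather than a denominator.

\begin{cor}\label{zones}
For this map $f$ there are conformal embeddings $\varphi_i$ of neighborhoods of
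$\Delta$, integers $q_i$ and rotations $R^{(i)}$ of finite order greater than
$d$, $i\in\N$, such that:
\begin{enumerate}[(1)]
\item the discs $f^j\varphi_i(\Delta)$, for $i\in\N$ and $0\le j<q_i$, are
pairwise disjoint subsets of $\D_2\setminus\{0\}$, and
$f^{q_i}\varphi_i=\varphi_iR^{(i)}$;
\item the orbit of $\varphi_i(0)$ lies in $\D_1$ and tends to $0$ as
$i\to\infty$, while the orbit of each point of $\varphi_i(\partial\Delta)$ leaves
$\Delta$;
\item the elements $d\,\ell_f(0,\varphi_i(0))$ of $\R/\Z$ have pairwise distinct
finite orders.
\end{enumerate}
\end{cor}

\begin{proof}
Let $c$ be a point of one of the small cycles, with period $q$ and return map of
order $a$. Consider the interior of the set of points whose forward orbit stays
in $\D_2$, and let $\Omega$ be its component containing $c$. It is simply
connected by the maximum principle. We have $f^{qa}=\id$ on $\Omega$, so
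$0\notin\Omega$. In a Riemann coordinate centred at $c$, the map $f^q$ is a
rotation of order $a$.

An iterate of $f$ that preserves $\Omega$ commutes with $f^q$, and so it fixes
$c$. Hence $\Omega$ has period exactly $q$, and distinct small cycles give
disjoint cycles of components. By analytic continuation of the identity
$f^{qa}=\id$, the quantity $\max_{j<qa}|f^j(z)|$ tends to $2$ as
$z\to\partial\Omega$. A large closed subdisc of $\Omega$ therefore satisfies (1)
and (2).

Finally, the rational numbers $\ell_f(0,c)$ tend to $\alpha$ modulo $1$. So (3)
holds for a subsequence.
\end{proof}

\section{Trees of periodic discs}\label{trees}

In this section we fix:
\begin{itemize}
\item a rotation $R$ of finite order $a_0>d$;
\item a relatively open set $O\subset\Delta$ that meets every $R$-orbit in
$\partial\Delta$;
\item a number $\delta$ with $0<\delta<\mathrm{dist}(0,O)/10$.
\end{itemize}
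Later $O$ will consist of points whose orbits leave the unit disc, so that the
germ at $0$ does not see them. We construct a perturbation $G_u$ of $R$ for each
labelling $u$.

A \emph{chart} of a closed disc $B$ is a conformal embedding of a neighborhood of
$\Delta$ that maps $\Delta$ onto $B$. The image of $0$ is the \emph{centre} of
$B$. We will use the following consequence of compactness.

\begin{obs}\label{collar}
Let $G_*$ permute a finite family of disjoint discs, acting by rotations in
given charts. Suppose that $G_*^N=\id$ on their union and that each $G_*$-orbit
in their boundary meets $O$. Then there is $\rho<1$ with the following property.
If $G$ is a homeomorphism of the union close enough to $G_*$, then each point of
the \emph{collar} $\{|z|\ge\rho\}$, read in the charts, has an iterate $G^j$ in
$O$ with $0\le j<N$.
\end{obs}

\subsection{The unlabelled map}
Stage $n$ of the construction consists of commuting diffeomorphisms
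$G_n,T_0,\dots,T_{n-1}$ of $\Delta$, a disc $W_n$ with a chart $\phi_n$, and
integers $N_n$ and $a_n>d$. Let $\Gamma_n$ be the group generated by these
diffeomorphisms. For $v\in\Ft^n$ put $T^v=\prod T_j^{v_j}$, with exponents in
$\{0,1\}$. We require:
\begin{enumerate}[(i)]
\item the discs $G_n^jT^v(W_n)$, for $0\le j<N_n$ and $v\in\Ft^n$, are pairwise
disjoint, and the elements of $\Gamma_n$ are holomorphic near their union
$\cZ_n$;
\item $G_n^{N_n}\phi_n=\phi_nR_n$, where $R_n$ is a rotation of order $a_n$;
\item on $\cZ_n$, each $T_j^2$ coincides with a power of $G_n$;
\item each $G_n$-orbit in $\partial\cZ_n$ meets $O$.
\end{enumerate}
The discs in (i) are the \emph{discs of level $n$}, and $v$ is their
\emph{address}. Stage $0$ is given by $G_0=R$, $W_0=\Delta$, $\phi_0=\id$ and
$N_0=1$.

By (i)--(iii), $\Gamma_n$ permutes the discs of level $n$, and $T_j$ changes the
$j$-th coordinate of the address. The maps $\gamma\phi_n$, $\gamma\in\Gamma_n$,
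give finitely many \emph{charts of level $n$}. Two charts of the same disc differ
by a power of $R_n$. So an $R_n$-invariant vector field with compact support in
$\D_1$ defines, through these charts, a $\Gamma_n$-invariant field supported in
$\cZ_n$.

Put $N_{n+1}=N_na_n$, so that $G_n^{N_{n+1}}=\id$ on $\cZ_n$. Let $\rho$ be given
by Remark \ref{collar}, and fix $\rho<\rho_1<\rho_2<1$. Choose $0<\sigma_n<\rho$
so that each chart of level $n$ maps $\Delta_{\sigma_n}$ within distance
$\delta2^{-n-1}$ of its centre. Then choose $\eta_n>0$ with
$\eta_n\le\delta2^{-n-2}$, with $\eta_n\le\eta_{n-1}/2$ if $n\geq1$, and with the
following property. If a homeomorphism $G$ permutes the discs of level $n$ as
$G_n$ does, and $|G-G_n|\le3\eta_n$ on $\cZ_n$, then
\begin{equation}\label{tol}
|\phi^{-1}G^{N_n}\phi-R_n|<\sigma_n\quad\text{for each chart $\phi$ of level $n$.}
\end{equation}

Consider the field
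\[
Y=iz\bigl(1-(z/\sigma_n)^{2a_n}\bigr)\partial_z .
\]
In the coordinate $y=z^{2a_n}/(z^{2a_n}-\sigma_n^{2a_n})$ it becomes
$2ia_ny\partial_y$. For $r<1$ the set $\{|y|\le r\}$ is a disc around $0$, the
\emph{central disc}. For $r'>1$ the set $\{|y|\ge r'\}$ is a union of $2a_n$
\emph{satellite discs}, one around each of the other zeros of $Y$. We choose $r$
and $r'$ so that all these discs lie in $\Delta_{\rho_1}$ and touch its boundary.

The coordinates $(y/r)^{1/(2a_n)}$ and $r'/y$ define charts of these discs. In
them the flow of $Y$ is a rotation, with angular speed $1$ and $-2a_n$
respectively. The rotation by $\pi/a_n$ permutes the satellites cyclically, and
it is the same rotation in the chart of the central disc.

Let $\chi,\chi'$ be smooth radial functions with values in $[0,1]$ and compact
support in $\D_1$. Take $\chi=1$ on $\Delta_{\rho_2}$ and $\chi'=1$ on a disc
containing the support of $\chi$. Let $a_{n+1}>\max(d,2N_{n+1})$ be a large prime
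number. Using the charts of level $n$, define
\[
\Phi_n=\exp\Bigl(\frac{\pi}{a_na_{n+1}}\,\chi Y\Bigr),\qquad
T_n=\exp\Bigl(\frac{\pi}{a_n}\,\chi'\,iz\partial_z\Bigr),\qquad G_{n+1}=\Phi_nG_n .
\]
The maps $\Phi_n$ and $T_n$ commute with each other and with $\Gamma_n$. Let
$W_{n+1}$ be the image under $\phi_n$ of one satellite, with the induced chart
$\phi_{n+1}$. Let $\cL_n$ be the union of the central discs of all the discs of
level $n$.

We check (i)--(iv) at stage $n+1$.
\begin{enumerate}[(i)]
\item The group generated by $R_n$ and the rotation by $\pi/a_n$ has order
$2a_n$, and acts simply transitively on the satellites. The map $\Phi_n$
preserves each satellite, and $\Phi_n$, $T_n$ are holomorphic near them. Note
that the address of a new disc extends that of the disc containing it.
\item On $\cZ_n$ we have $G_{n+1}^{N_{n+1}}=\Phi_n^{N_{n+1}}$. On a satellite,
$\Phi_n$ is a rotation of order $a_{n+1}$, which is prime to $N_{n+1}$.
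\item On $\cZ_{n+1}$ the maps $G_n$ and $\Phi_n$ have coprime orders, so both are
powers of $G_{n+1}$. Moreover $T_n^2$ is a power of $G_n^{N_n}$ there.
\item On a satellite or central disc, $G_{n+1}^{N_{n+1}}$ is a rotation of order
divisible by $a_{n+1}$. For large $a_{n+1}$, every orbit on the boundary of such
a disc therefore enters the collar, and then meets $O$ by Remark \ref{collar}.
This proves (iv) for $\cZ_{n+1}$ and also for $\cL_n$.
\end{enumerate}

By taking $a_{n+1}$ large we also ensure the following:
\begin{itemize}
\item $|\Phi_n-\id|\le\eta_n$, and Remark \ref{collar} applies to $G=G_{n+1}$;
\item $\Phi_n$ is holomorphic outside the collar, and $\Phi_n^j$ is
$(1+\delta)$-quasiconformal for $0\le j\le N_{n+1}$;
\item $|T_{n+1}-\id|\le\delta2^{-n-1}$.
\end{itemize}
For the last point, note that up to rotations the charts of level $n+1$ do not
depend on $a_{n+1}$, and that $T_{n+1}$ turns them by an angle at most
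$\pi/a_{n+1}$.

The maps $G_n$ and their inverses converge uniformly, so $G_\infty=\lim G_n$ is a
homeomorphism. Likewise $H_t=\lim T^{t|n}$ is a homeomorphism for each
$t\in\Ft^\N$, and it commutes with $G_\infty$. The family of all the $T^v$ and
their inverses is equicontinuous. All the centres lie in $\Delta_\delta$.

\subsection{Inserting the labels}\label{insert}
Fix $n$. On $\cL_n$ we have $G_\infty=G_{n+1}$, and $T_j=\id$ for $j>n$. In the
charts of the central discs, the elements of $\Gamma_{n+1}$ act by rotations of
order dividing $2a_na_{n+1}$. Apply Remark \ref{collar} to $G_{n+1}$ on $\cL_n$.
It gives a collar $\{|z|\ge\rho'\}$ and an exit time $N'$.

Let $\omega(r)$ be the maximum of $|\phi(z)-\phi(0)|$ over $|z|\le r$ and over
the charts $\phi$ of the central discs. The circle $|z|=\rho'$ meets $O$ in some
chart, so $\omega(\rho')\geq9\delta$. We can thus choose $r_0<r_1<\rho'$ with
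\[
\omega(r_1)=\delta2^{-k(n)},\qquad\omega(r_0)=\delta2^{-k(n)-n-1}.
\]

For small $b>0$, a cut-off gives a diffeomorphism $\Theta$ of $\C$ with
\[
\Theta(Z)=e^{-Z}\ \text{ for }|Z|\le b,\qquad\Theta(Z)=1-Z\ \text{ for }|Z|\ge2b,
\]
whose dilatation $K_\Theta$ tends to $1$ as $b\to0$. Fix $b<1/2$ with
$K_\Theta^2<1+\delta$. For $s>0$, let $X_s$ be the pull-back of
$-s\xi\partial_\xi$ by $Z\mapsto\xi=\Theta(sZ)$. Its flow is
$K_\Theta^2$-quasiconformal at all times. It equals $\partial_Z$ for
$|Z|\le b/s$, and $(1-sZ)\partial_Z$ for $|Z|\ge2b/s$.

\begin{lema}\label{twoflows}
If $s'<s$, the flows of $X_s$ and $X_{s'}$ are conjugate by a homeomorphism of
$\C$ that is the identity for $|Z|\le b/s$.
\end{lema}

\begin{proof}
Let $\nu$ be a homeomorphism of $\R/2\pi\Z$ with
$\nu(\vartheta)=s'\vartheta/s$ for $|\vartheta|\le b$. The map
$re^{i\vartheta}\mapsto r^{s'/s}e^{i\nu(\vartheta)}$ conjugates the flows of
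$-s\xi\partial_\xi$ and $-s'\xi\partial_\xi$. It sends $e^{-sZ}$ to $e^{-s'Z}$
when $|Z|\le b/s$.
\end{proof}

Let $m$ be a large multiple of $2a_na_{n+1}$. Put $Z=z^{-m}$ and $s_j=br_j^m$ for
$j=0,1$. The field $X_{s_j}$ lifts to a smooth field in $z$, invariant under the
rotation of order $m$. The two lifts coincide for $|z|\ge r_1$. Multiply both by
one radial cut-off, equal to $1$ near $\Delta_{\rho'}$ and with compact support
in $\D_1$. Call the results $X^0$ and $X^1$.

In $\Delta_{\rho'}$ the field $X^j$ has a repelling zero at $0$, and $m$
attracting zeros, given by $z^m=s_j$. They have modulus $b^{1/m}r_j$, and each is
joined to $0$ by a radial trajectory. We take $m$ so large that, for $j=1$, some
chart $\phi$ and some attracting zero $z$ satisfy
\begin{equation}\label{far}
|\phi(z)-\phi(0)|\ge\omega(r_1)/2 .
\end{equation}

Given a labelling $u$, define $\Lambda_u$ on each central disc of level $n$ and
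address $v$ as the map $\exp(\tau X^{u(v)})$, read in a chart. It commutes with
$G_{n+1}$ on $\cL_n$. We choose $\tau>0$, depending on $n$ but not on $u$, so
small that:
\begin{itemize}
\item $|\Lambda_u-\id|\le\eta_n$, and Remark \ref{collar} applies to
$G=\Lambda_uG_{n+1}$;
\item the trajectories of duration $\tau$ starting in $\Delta_{\rho'}$ stay in
the region where the cut-off is $1$;
\item $\Lambda_u^j$ is $(1+\delta)K_\Theta^{-2}$-quasiconformal for
$0\le j\le N'$.
\end{itemize}

Do this at each level $n$, put $\Lambda_u=\id$ outside the disjoint sets
$\cL_n$, and define
\[
G_u=\Lambda_uG_\infty .
\]
The images of the $m$ attracting zeros in a central disc will be called the
\emph{companions} of its centre.

\subsection{Properties of the labelled maps}

\begin{prop}\label{disc}
The homeomorphism $G_u$ equals $R$ near $\partial\Delta$, depends continuously on
$u$, and has the following properties.
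\begin{enumerate}[(1)]
\item $|G_u-R|\le\delta$. The map $G_u$ is $(1+\delta)$-quasiconformal, and so is
$G_u^j$ on the open set of points $z$ such that
$z,\dots,G_u^{j-1}(z)\notin\overline O$.
\item $G_u$ permutes the discs of level $n$ as $G_n$ does, and satisfies
\eqref{tol}. It agrees with $G_n$ on the centres of levels $n$ and $n+1$.
\item A cycle disjoint from $\overline O$ is repelling if and only if it consists
of centres, and attracting if and only if it consists of companions. A centre of
level $n$ has period $N_n$, and the period of its companions is a multiple of
$N_na_{n+1}$. For each companion there is an orbit asymptotic to the orbit of
the centre in the past and to that of the companion in the future. All these
orbits lie in $\Delta_{2\delta}$.
\item Let $v\in\Ft^n$. If $u(v)=0$, each centre of address $v$ is within
$\delta2^{-n}$ of its companions. If $u(v)=1$, some centre of address $v$ is at
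distance at least $\varepsilon_{k(n)}$ from one of its companions, where
$\varepsilon_k>0$ does not depend on $n$, $v$ or $u$.
\item If $u\approx u'$, then $G_u$ and $G_{u'}$ are conjugate by a homeomorphism
$H$ with $|H-\id|\le3\delta$ that is the identity near $\partial\Delta$.
\end{enumerate}
\end{prop}

\begin{proof}
The choice of the $\eta_n$ gives the continuity in $u$ and the bound
$|G_u-G_n|\le3\eta_n$ on $\cZ_n$. All the perturbations made from stage $n$ on
preserve the discs of level $n$ and fix the centres of levels $n$ and $n+1$. This
proves (2) and the first assertion of (1).

Put $\mathcal A_n=\cZ_n\setminus(\cZ_{n+1}\cup\cL_n)$. The sets $\mathcal A_n$
and $\cL_n$ are invariant, and $G_u=G_{n+1}$ on $\mathcal A_n$.

(1) Consider an orbit segment that avoids $O$. In $\mathcal A_n$ the iterate is
conformal until the first visit to the collar, and at most $N_{n+1}$ steps
follow. In $\cL_n$ it is $K_\Theta^2$-quasiconformal until the first visit to the
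collar, and at most $N'$ steps follow. In both cases the dilatation is at most
$1+\delta$.

Now let $G_u^{(p)}$ be the diffeomorphism equal to $G_p$ on $\cZ_p$ and to $G_u$
elsewhere. It is conformal on $\cZ_p$. By the above it satisfies the dilatation
bounds in (1). These bounds pass to the uniform limit $G_u$.

(3) Periods in $\cZ_n$ are multiples of $N_n$, which tends to infinity. So a
cycle lies in some $\mathcal A_n$ or $\cL_n$. If it avoids $O$, it avoids the
corresponding collar.

In $\mathcal A_n$, an iterate of $G_u$ near the cycle is then given by the
periodic flow of $Y$ at a rational multiple of its period. So some iterate is the
identity near the cycle.

In $\cL_n$, an iterate is a map of the flow of the lifted field $X_{s_j}$, whose
only periodic points are its zeros. The radial trajectories give the connecting
orbits. They stay within $\omega(r_1)\le\delta$ of the centres. On the companions
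$G_u^{N_n}=G_{n+1}^{N_n}$ is a rotation of order divisible by $a_{n+1}$.

(4) The first assertion follows from the choice of $r_0$. By \eqref{far}, the
second holds for one address, with the constant $\delta2^{-k(n)-1}$. The maps
$T^v$ carry the charts at this address to the charts at the other addresses, up
to rotations of order dividing $m$. Their equicontinuity gives $\varepsilon_k$.

(5) Let $t$ be as in the definition of $\approx$. Since $t_0=0$, we have
$|H_t-\id|\le\delta$. The map $H_t$ conjugates $G_u$ to $G_{u''}$, where
$u''(v+t|n)=u(v)$. The set of levels where $u''$ and $u'$ differ is thin.

At such a level $n$, the homeomorphism of Lemma \ref{twoflows} lifts to a
homeomorphism of the $z$-plane supported in $\Delta_{r_1}$. This lift commutes
with the rotation of order $m$ and conjugates the flows of $X^0$ and $X^1$. Apply
it, or its inverse, in all the central discs whose address $v$ satisfies
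$u''(v)\ne u'(v)$. We obtain a conjugacy between $G_{u''}$ and $G_{u'}$ on
$\cL_n$, which moves points by at most $2\delta2^{-k(n)}$.

The weight tends to infinity along a thin set of levels, and the sets $\cL_n$ are
disjoint. So these conjugacies fit together into a homeomorphism of $\Delta$. Its
composition with $H_t$ is the required map $H$.
\end{proof}

\section{Proof of Theorem \ref{C}}\label{proofC}

\subsection{The germs $f_\bu$}
Take $f,\varphi_i,q_i,R^{(i)}$ from Corollary \ref{zones}, and put
\[
\Omega_i=\bigcup_{j<q_i}f^j\varphi_i(\Delta),\qquad
O_i=\{z\in\Delta:|f^j\varphi_i(z)|>1\text{ for some }0\le j<q_i\}.
\]
The set $O_i$ meets each $R^{(i)}$-orbit in $\partial\Delta$, and
$0\notin\overline{O_i}$. Choose $0<\delta_i<\mathrm{dist}(0,O_i)/10$ such that
\begin{equation}\label{twb}
\sum_i\delta_i\iint_{\Omega_i}\frac{dx\,dy}{|z|^2}<\infty ,
\end{equation}
and such that, for all $j$ and all $z,z'\in\Delta$,
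\begin{equation}\label{tangent}
|z-z'|\le3\delta_i\ \Longrightarrow\
|f^j\varphi_i(z)-f^j\varphi_i(z')|\le\frac{\mathrm{dist}(0,\Omega_i)}{i+2}.
\end{equation}
Let $G_{i,u}$ be the maps constructed in Section \ref{trees} from $R^{(i)}$,
$O_i$ and $\delta_i$. Define $F_\bu$ on $\D_2$ by
\[
F_\bu=\varphi_i\,G_{i,u_i}\,(f^{q_i-1}\varphi_i)^{-1}\ \text{ on }
f^{q_i-1}\varphi_i(\Delta),\qquad F_\bu=f\ \text{ elsewhere}.
\]
In each chart $f^j\varphi_i$, the first return map of $F_\bu$ is $G_{i,u_i}$. The
map $F_\bu$ is the uniform limit of the maps obtained by making finitely many of
these modifications. So it is a quasiconformal embedding, and it depends
continuously on $\bu$. By \eqref{tangent} we have $|F_\bu/f-1|\le1/2$, and
$F_\bu(z)/f(z)\to1$ as $z\to0$.

An orbit segment of $F_\bu$ in $\D_1\cap\Omega_i$ corresponds to an orbit segment
of $G_{i,u_i}$. Except possibly for the first one, the points to which
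$G_{i,u_i}$ is applied lie outside $\overline{O_i}$. So Lemma \ref{straight}
applies with $U=\D_1$. We have $K\le(1+\delta_i)^2$ on $\Omega_i$, and $K=1$
almost everywhere outside $\bigcup\Omega_i$. Let $\psi_\bu$ be the resulting
homeomorphism, and put
\[
f_\bu=\psi_\bu F_\bu\psi_\bu^{-1}.
\]
This germ is holomorphic and is a Borel function of $\bu$.

The Teichm\"uller--Wittich--Belinskii theorem \cite[Ch.~V, \S6]{LV} states that a
quasiconformal map $\psi$ fixing $0$, whose dilatation $K_\psi$ makes
$(K_\psi-1)/|z|^2$ integrable near $0$, is such that $\psi(z)/z$ has a limit in
$\C^*$. By \eqref{twb} it applies to $\psi_\bu$. In particular
$f_\bu'(0)=f'(0)$.

\subsection{Proof of (a)}
For large $i$, let $H_i$ be the conjugacy given by Proposition \ref{disc}(5).
Define $H$ as $H_i$ in each chart $f^j\varphi_i$, $0\le j<q_i$, for these $i$,
and as the identity elsewhere. By \eqref{tangent}, $H$ is a homeomorphism and
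$H(z)/z\to1$. The finitely many remaining sets $\Omega_i$ stay away from $0$, so
$H$ conjugates the germs $F_\bu$ and $F_{\bu'}$. Take
$h=\psi_{\bu'}H\psi_\bu^{-1}$.

\subsection{Proof of (b)}
Write $F=F_\bu$ and $F'=F_{\bu'}$, and let $h$ be a germ of homeomorphism that
conjugates $F^d$ to $F'^{\pm d}$. We transport the discs, centres and companions
to $\Omega_i$ by the charts $f^j\varphi_i$, and we say that they have
\emph{index} $i$. By \eqref{tangent}, the sets
$\bigcup_jf^j\varphi_i(\Delta_{2\delta_i})$ tend to $0$. They contain the
centres, companions and connecting orbits of index $i$. The proof has five
steps.

\medskip\noindent\textbf{Step (i).} \emph{The hyperbolic periodic points of $F$
near $0$ are the centres and the companions.}

For cycles in $\Omega_i$ this is Proposition \ref{disc}(3). Suppose that a
hyperbolic cycle lies in no $\Omega_i$. These sets are closed and invariant, so
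none of them meets its basin. Hence $F=f$ near the cycle, which contradicts
Proposition \ref{small}.

\medskip\noindent\textbf{Step (ii).} \emph{For large $i$, the map $h$ preserves
the index $i$.}

By Lemma \ref{link}(2), $\ell_F(0,x)=\ell_F(0,\varphi_i(0))$ for every periodic
point $x\in\Omega_i$. Since $|F/f-1|\le1/2$, we can choose $\theta_F(0,\cdot)$
and $\theta_f(0,\cdot)$ to agree wherever $F=f$. This includes the orbit of
$\varphi_i(0)$. So $\ell_F(0,x)=\ell_f(0,\varphi_i(0))$, and the same holds for
$F'$. By Lemma \ref{link}(1) and Corollary \ref{zones}(3), $h$ maps the
hyperbolic periodic points of index $i$ of $F$ bijectively onto those of $F'$.

We now fix a large $i$, and write $q=q_i$, $u=u_i$, $u'=u_i'$.

\medskip\noindent\textbf{Step (iii).} \emph{The map $h$ sends centres of level
$n$ to centres of level $n$.}

A point of period $N$ for $F$ has period $N/\gcd(N,d)$ for $F^d$. This number
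increases strictly when $N$ is multiplied by an integer greater than $d$. The
centres of level $n$ have period $qN_n$ for $F$, and all the $a_n$ exceed $d$. So
their periods for $F^d$ increase strictly with $n$. Likewise the period of every
companion is greater than that of the centres of level $0$.

Thus the hyperbolic points of index $i$ and least period are repelling for $F^d$
and for $F'^d$. This excludes the exponent $-d$. Hence $h$ preserves the
repelling points, and their period determines their level.

\medskip\noindent\textbf{Step (iv).} \emph{The map $h$ preserves the nesting of
the discs.}

Let $c$ and $c'$ be centres of levels $n$ and $n+1$. If $c'$ is not in the disc
of level $n$ centred at $c$, then $qN_n\ell_F(c,c')=0$ by Lemma \ref{link}(2). If
it is in that disc, Lemma \ref{link}(3) and Proposition \ref{disc}(2) show that
$qN_n\ell_F(c,c')$ is the angle of $R_n$, which has order $a_n>d$. So $c'$ lies
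in the disc of $c$ if and only if
\[
qN_n\,d\,\ell_F(c,c')\ne0 .
\]
By Lemma \ref{link}(1), $h$ preserves this condition.

Let $c_n$ be the centre of $\varphi_i(W_n)$, whose address is $0_n$. The points
$h(c_n)$ are the centres of nested discs. So there is $t\in\Ft^\N$ such that
$h(c_n)$ has address $t|n$ for every $n$.

\medskip\noindent\textbf{Step (v).} \emph{Comparison of the labels.}

Let $s$ be a companion of a centre $c$. The image under $h$ of a connecting orbit
is asymptotic in the past to the orbit of $h(c)$. So it lies in the cycle of
central discs of $h(c)$, and $h(s)$ lies in the central disc of $h(c)$. Being
attracting, $h(s)$ is a companion of $h(c)$. The same argument applies to
$h^{-1}$.

Suppose that $u(0_n)=1$ and $u'(t|n)=0$ for infinitely many $n$ of one weight. By
Proposition \ref{disc}(4), for each such $n$ there are a centre $c$ of address
$0_n$ and a companion $s$ whose distance is bounded below independently of $n$.
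After applying $F^j$ with some $0\le j<d$, we may assume that $c$ is in the
$F^d$-orbit of $c_n$; the distance remains bounded below. Then $h(c)$ has address
$t|n$, so $|h(c)-h(s)|=O(2^{-n})$. This contradicts the uniform continuity of
$h^{-1}$.

In the same way, the uniform continuity of $h$ excludes $u(0_n)=0$ and
$u'(t|n)=1$ for infinitely many $n$ of one weight. Hence $u\rightsquigarrow u'$.
\qed

\section{Proof of Theorem \ref{A}}\label{proofA}

We prove a statement that will also serve for foliations.

\begin{prop}\label{wild}
Let $\sim$ be an analytic equivalence relation, and let $\bu\mapsto\Xi(\bu)$ be a
Borel map into its domain. Suppose that
\[
\bigl(u_i\approx u_i'\text{ for all large }i\bigr)\Longrightarrow
\Xi(\bu)\sim\Xi(\bu')\Longrightarrow
\bigl(u_i\rightsquigarrow u_i'\text{ for all large }i\bigr).
\]
Then $\sim$ is wild.
\end{prop}

\begin{proof}
A \emph{tree on $\N$} is a nonempty set of finite sequences of integers that is
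closed under taking initial segments. The trees with an infinite branch form a
complete analytic set \cite[27.1]{Kechris}.

Enumerate the finite sequences as $s_0=\emptyset,s_1,s_2,\dots$, and let
$\mathcal T$ be a tree. For each level $n$, define a linear form on $\Ft^n$ by
$\xi_n(v)=\sum v_j$. The sum runs over the indices $1\le j<n$ such that
$s_j\in\mathcal T$ and $s_j$ is either $s_{k(n)}$ or an immediate successor of
$s_{k(n)}$. Put $b_n=1$ if $k(n)=0$, and $b_n=0$ otherwise. The labellings
\[
u(v)=\xi_n(v),\qquad u'(v)=\xi_n(v)+b_n\qquad(v\in\Ft^n)
\]
depend continuously on $\mathcal T$.

Suppose that $\mathcal T$ has an infinite branch. Put $t_j=1$ if $j\ge1$ and
$s_j$ is on this branch, and $t_j=0$ otherwise. Fix $k$, and let $n$ be a large
level of weight $k$. The sum $\xi_n(t|n)$ has one nonzero term if $k=0$, two if
$k\ge1$ and $s_k$ is on the branch, and none otherwise. So $\xi_n(t|n)=b_n$, and
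$u'(v+t|n)=u(v)$ for all $v$. Thus $u\approx u'$.

Conversely, suppose that $u\rightsquigarrow u'$. Then there is $t$ such that
$\xi_n(t|n)=b_n$ for all large $n$ of each weight. The weight $0$ gives an
immediate successor $s_j\in\mathcal T$ of $\emptyset$ with $t_j=1$. If $k\ge1$,
$s_k\in\mathcal T$ and $t_k=1$, then the weight $k$ gives an immediate successor
$s_j\in\mathcal T$ of $s_k$ with $t_j=1$. So $\mathcal T$ has an infinite branch.

Therefore $\Xi(u,u,\dots)\sim\Xi(u',u',\dots)$ if and only if $\mathcal T$ has an
infinite branch. This shows that $\sim$ is complete analytic.

To reduce $\mathsf E_1$, associate with a sequence $(x_i)$ the labellings
$u_i(v)=x_i(k(n))$, $v\in\Ft^n$. For two such labellings, each of the relations
$\approx$ and $\rightsquigarrow$ is equivalent to equality.
\end{proof}

Theorem \ref{A} follows by taking $\Xi(\bu)=f_\bu$, with $d=1$ in Theorem
\ref{C}. \qed

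\section{Proof of Theorem \ref{B}}\label{proofB}

\subsection{Reduction and holonomy of $\F_A$}
We have
\[
\frac{\omega_A}{PQ}=\frac{dQ}Q+\lambda\frac{dP}P+\lambda Q\,A(P,Q)\,dP .
\]
On an embedded resolution of $S$, with total transform $D$, this is a
logarithmic form. Its residues along the components of $D$ are positive and do
not depend on $A$. So $D$ is invariant, and the singular points of the lifted
foliation are the corners of $D$. They are saddles whose indices do not depend on
$A$. This proves the assertions made before Theorem \ref{B}.

The foliation $\F_A$ is the pull-back by $(P,Q)$ of the saddle
\begin{equation}\label{saddle}
x\,dy+\lambda y(1+xyA(x,y))\,dx=0 .
\end{equation}
Every saddle with eigenvalue ratio $-\lambda$ can be written in this form with
$A\in\K$. Indeed, take the separatrices as axes, which gives
$x\,dy+\lambda y(1+a)\,dx$ with $a(0)=0$. Linearize the field
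$y(1+a(0,y))\partial_y$, remove $a(x,0)$ by multiplying $y$ by a function of $x$,
and rescale.

Let $g_A\in\Diff_{-\lambda}$ be the holonomy of the $x$-axis for \eqref{saddle},
computed on the transversal $\{x=1\}$. P\'erez-Marco and Yoccoz \cite{PMY} proved
that, for $\lambda>0$, every element of $\Diff_{-\lambda}$ is holomorphically
conjugate to the holonomy of such a saddle, and hence to some $g_A$.

The choice of $A$ can be made Borel. The triples $(f,A,\phi)$ with
$\phi f=g_A\phi$ form a closed subset of the $\sigma$-compact space
$\Diff_{-\lambda}\times\K\times\Diff(\C,0)$. So the corresponding pairs $(f,A)$
form a $\sigma$-compact set. By the Arsenin--Kunugui theorem
\cite[18.18]{Kechris}, it contains the graph of a Borel map $f\mapsto A(f)$.

\subsection{From foliations to holonomies}
Let $d$ be the intersection number of $\{P=0\}$ and $C=\{Q=0\}$.

\begin{lema}\label{down}
If $\lambda$ is irrational and not quadratic, and $\F_A$ is topologically
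equivalent to $\F_{A'}$, then $g_A^d$ is topologically conjugate to $g_{A'}^{d}$
or to $g_{A'}^{-d}$.
\end{lema}

\begin{proof}
The map $(P,Q)$ is a local biholomorphism along $C\setminus\{0\}$, and sends $C$
onto the $x$-axis with degree $d$. So the holonomy of $C$ for $\F_A$ is conjugate
to $g_A^d$. Similarly, the holonomy of a branch of $\{P=0\}$ has multiplier
$e^{-2\pi id'/\lambda}$ for some integer $d'\geq1$.

Let $\Psi$ be an equivalence. The set $\Psi(C)\setminus\{0\}$ is closed in a
punctured neighborhood of $0$ and is locally a plaque. By the Remmert--Stein
theorem, $\Psi(C)$ is a separatrix, hence a branch of $S$. The map $\Psi$ sends a
generator of the fundamental group of $C\setminus\{0\}$ to a generator for this
branch. The holonomies along these two loops are topologically conjugate.

By Naishul's theorem \cite{Naishul}, topologically conjugate germs with
multipliers of modulus $1$ have equal or complex conjugate multipliers. If
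$\Psi(C)$ were a branch of $\{P=0\}$, we would get
$d\lambda\equiv\pm d'/\lambda$ modulo $\Z$, and $\lambda$ would be quadratic. So
$\Psi(C)=C$, and the lemma follows.
\end{proof}

\subsection{From holonomies to foliations}
The next lemma adapts the path lifting method of Mattei and Moussu \cite{MM}.

\begin{lema}\label{up}
Suppose that $hg_A=g_{A'}h$, where $h$ is an orientation preserving germ of
homeomorphism and $h(y)/y\to c\in\C^*$. Then $\F_A$ and $\F_{A'}$ are
topologically equivalent, by a homeomorphism that preserves the orientations of
the space and of the leaves.
\end{lema}

\begin{proof}
\emph{First integrals.} Let $0<|x|\le1$, let $y$ be small, and fix a value of
$\log x$ with bounded imaginary part. Consider the path that goes radially from
$x$ to the unit circle, and then along the circle to $1$, as prescribed by
$\log x$. Lift it to the leaf of \eqref{saddle} through $(x,y)$, and let
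$(1,J_A(x,y))$ be the endpoint. Then $J_A$ is a multivalued holomorphic first
integral. Adding $2\pi i$ to $\log x$ replaces $J_A$ by $g_A^{-1}\circ J_A$.

Along the radial part, the ordinate above a point of modulus $r$ is bounded by
$|y|(|x|/r)^{\lambda/2}$, because $|xyA|\le1/2$. Integrating \eqref{saddle} gives
\[
\log J_A=\log y+\lambda\log x+O(|y|\,|x|^\nu),\qquad
\nu=\tfrac12\min(1,\lambda/2).
\]
Put $I_A=J_A(P,Q)$, $L_A=\log I_A$ and $L=\log Q+\lambda\log P$. Then $I_A\to0$
and $L_A-L\to0$ uniformly as the point tends to $S$. The same holds for $A'$.

\emph{A transverse field.} We work on the embedded resolution, near the
exceptional divisor. We cover the latter by finitely many charts in which
\[
D=\{x_1=0\},\ L=a_1\log x_1,\qquad\text{or}\qquad
D=\{x_1x_2=0\},\ L=a_1\log x_1+a_2\log x_2,
\]
up to additive constants. Distances and derivatives will be measured in the
\emph{logarithmic coordinates} $(\log x_1,x_2)$ or $(\log x_1,\log x_2)$. The
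changes between these coordinates have bounded derivatives. By the Cauchy
estimates, $L_A-L$ and $L_{A'}-L$ tend to $0$ in the $C^1$ sense as the point
tends to $D$.

Glue the fields $a_1^{-1}x_1\partial_{x_1}$ by a partition of unity. We obtain a
smooth field $V$ of type $(1,0)$, tangent to $D$, with $dL(V)=1$ and with bounded
derivatives in logarithmic coordinates. For $\tau\in\C$, let $e^{\tau V}$ be the
time-one map of the real field defined by $\tau V$. It preserves $D$, it
satisfies $L\circ e^{\tau V}=L+\tau$, and it is $C^1$-close to the identity for
small $\tau$. Put $H_0=e^{(\log c)V}$.

\emph{The equivalence.} For $z\notin D$ near $D$, consider the equation in $\tau$
\begin{equation}\label{tau}
L_{A'}\bigl(e^{\tau V}H_0(z)\bigr)=\log h\bigl(I_A(z)\bigr).
\end{equation}
We take the logarithm on the right that equals $L(z)+\log c+o(1)$. The left side
is $L(z)+\log c+\tau+o(1)$, where the error is $C^1$-small in $(\tau,z)$. So there
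is a unique small solution $\tau(z)$. It is continuous, and tends to $0$ as
$z\to D$. Since $hg_A=g_{A'}h$, it does not depend on the choice of $\log P$.
Define
\[
H(z)=e^{\tau(z)V}H_0(z)\ \text{ off }D,\qquad H=H_0\ \text{ on }D .
\]
This map is continuous, it preserves $D$ and its complement, and
$I_{A'}\circ H=h\circ I_A$.

Let us show that $H$ is injective. If $H(z_1)=H(z_2)$ off $D$, then $z_1$ and
$z_2$ are close in logarithmic coordinates, and $I_A(z_1)=I_A(z_2)$. So they lie
on one small plaque of $\F_A$, which is $C^1$-close to a level set of $L$. On
this plaque the right side of \eqref{tau} is constant and $dL=o(1)$. By the
implicit function theorem, $\tau$ is smooth there and $d\tau=o(1)$. So the
restriction of $H$ to the plaque is $C^1$-close to that of $H_0$, and $z_1=z_2$.

By invariance of domain, $H$ induces a germ of homeomorphism of $(\C^2,0)$. It
preserves $S$ and sends the plaques of $\F_A$ onto those of $\F_{A'}$. It
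preserves the orientation of the plaques, because $H_0$ preserves $dL$ and the
orientation of the space. It preserves the transverse orientation because $h$
does.
\end{proof}

\subsection{End of the proof}
If $\lambda$ is a Brjuno number, all the germs $g_A$ are holomorphically
conjugate. So all the $\F_A$ are topologically equivalent, by Lemma \ref{up}.

Otherwise $-\lambda$ is not a Brjuno number either, and $\lambda$ is not
quadratic. Apply Theorem \ref{C} with $\alpha=-\lambda$ and with the intersection
number $d$, and put $\Xi(\bu)=A(f_\bu)\in\K$. Theorem \ref{C}(a) and Lemma
\ref{up} give the first implication required in Proposition \ref{wild}. Lemma
\ref{down} and Theorem \ref{C}(b) give the second. So topological equivalence on
$(\F_A)_{A\in\K}$ is wild. \qed

\begin{thebibliography}{99}
\bibitem{AK} {\sc D.~V. Anosov, A.~B. Katok}, {\it New examples in smooth ergodic
theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. {\bf 23} (1970).
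\bibitem{Biswas1} {\sc K. Biswas}, {\it Complete conjugacy invariants of
nonlinearizable holomorphic dynamics}, arXiv:0903.2394.
\bibitem{Biswas2} {\sc K. Biswas}, {\it Quasi-conformal deformations of
nonlinearizable germs}, arXiv:1001.0290.
\bibitem{Brjuno} {\sc A.~D. Brjuno}, {\it Analytical form of differential
equations}, Trans. Moscow Math. Soc. {\bf 25} (1971) and {\bf 26} (1972).
\bibitem{Questions} {\sc J. Buzzi et al.}, {\it Open questions in descriptive set
theory and dynamical systems}, arXiv:2305.00248.
\bibitem{CLS} {\sc C. Camacho, A. Lins Neto, P. Sad}, {\it Topological invariants
and equidesingularization for holomorphic vector fields}, J. Differential Geom.
{\bf 20} (1984).
\bibitem{Deka} {\sc K. Deka, F. Garc\'ia-Ramos, K. Kasprzak, P. Kunde,
D. Kwietniak}, {\it The conjugacy and flip conjugacy problem for Cantor minimal
systems}, arXiv:2609.14656.
\bibitem{FG} {\sc M. Foreman, A. Gorodetski}, {\it Anti-classification results for
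smooth dynamical systems}, arXiv:2206.09322.
\bibitem{FRW} {\sc M. Foreman, D. Rudolph, B. Weiss}, {\it The conjugacy problem in
ergodic theory}, Ann. of Math. {\bf 173} (2011).
\bibitem{GG} {\sc J.-M. Gambaudo, \'E. Ghys}, {\it Enlacements asymptotiques},
Topology {\bf 36} (1997).
\bibitem{Goncharuk} {\sc N. Goncharuk}, {\it Anti-classification for flows on
two-tori}, arXiv:2503.18847.
\bibitem{Kechris} {\sc A.~S. Kechris}, {\it Classical descriptive set theory},
Graduate Texts in Mathematics {\bf 156}, Springer (1995).
\bibitem{KL} {\sc A.~S. Kechris, A. Louveau}, {\it The classification of
hypersmooth Borel equivalence relations}, J. Amer. Math. Soc. {\bf 10} (1997).
\bibitem{LV} {\sc O. Lehto, K.~I. Virtanen}, {\it Quasiconformal mappings in the
plane}, 2nd edition, Springer (1973).
\bibitem{MMS} {\sc D. Mar\'in, J.-F. Mattei, \'E. Salem}, {\it Topological moduli
space for germs of holomorphic foliations}, Int. Math. Res. Not. (2020).
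\bibitem{Survey} {\sc D. Mar\'in, J.-F. Mattei, \'E. Salem}, {\it Topology of
singular foliation germs in $\C^2$}, arXiv:2301.10698.
\bibitem{MM} {\sc J.-F. Mattei, R. Moussu}, {\it Holonomie et int\'egrales
premi\`eres}, Ann. Sci. \'Ecole Norm. Sup. {\bf 13} (1980).
\bibitem{Naishul} {\sc V.~A. Naishul}, {\it Topological invariants of analytic and
area preserving mappings and their application to analytic differential equations
in $\C^2$ and $\C P^2$}, Trans. Moscow Math. Soc. (1983).
\bibitem{PM} {\sc R. P\'erez-Marco}, {\it Sur les dynamiques holomorphes non
lin\'earisables et une conjecture de V.~I. Arnold}, Ann. Sci. \'Ecole Norm. Sup.
{\bf 26} (1993).
\bibitem{PMY} {\sc R. P\'erez-Marco, J.-C. Yoccoz}, {\it Germes de feuilletages
holomorphes \`a holonomie prescrite}, Ast\'erisque {\bf 222} (1994).
\bibitem{Sullivan} {\sc D. Sullivan}, {\it On the ergodic theory at infinity of an
arbitrary discrete group of hyperbolic motions}, Ann. of Math. Stud. {\bf 97}
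(1981).
\bibitem{Tukia} {\sc P. Tukia}, {\it On two-dimensional quasiconformal groups},
Ann. Acad. Sci. Fenn. Ser. A I Math. {\bf 5} (1980).
\bibitem{Yoccoz} {\sc J.-C. Yoccoz}, {\it Th\'eor\`eme de Siegel, nombres de Bruno
et polyn\^omes quadratiques}, Ast\'erisque {\bf 231} (1995).
\end{thebibliography}
\end{document}
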